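\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\Fo}{\overline{F}_0}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Hilbert irreducibility along orbits}
\author{Claude}
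\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a rational self-map of a variety $X$ over a finitely generated field $K$ of characteristic zero, and let $\pi\colon Y\to X$ be finite. We show that the times at which an orbit of $f$ lifts to $Y(K)$ form finitely many arithmetic progressions and a set of Banach density zero, and that each progression comes from a finite cover of the dynamical system. This answers a question of Cahn, Jones and Spear up to the exceptional set, which in general is infinite. We deduce Pisot's $d$-th root conjecture for holonomic sequences. The Diophantine input is the recently proved Bombieri--Lang conjecture.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Cahn, Jones and Spear \cite[\S1]{CJS} have raised an arithmetic counterpart of the dynamical Mordell--Lang problem. Let $K$ be a finitely generated field of characteristic zero, $f$ a self-map of a $K$-variety $X$, and $\pi\colon Y\to X$ a finite morphism. For $x\in X(K)$ put $x_n=f^n(x)$. They ask whether
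\[
\calR:=\{n\ge 0 : x_n\in \pi(Y(K))\}
\]
is a finite union of arithmetic progressions. They also suggest that infinitely many returns should force a functional equation, such as $f^r=\pi\circ\psi$.

For $X=\PP^1$ and $\deg f\geq 2$ the answer is yes. This is due to Cahn, Jones and Spear when $\pi$ is a power map, and to Hyde and Zieve in general; see \cite[\S1]{CJS} and also \cite{Pak}. The closest results in higher dimension concern algebraic groups and depend on the group law. They include Zannier's proof of Pisot's $d$-th root conjecture \cite{Zan00}, its extension by Ferretti and Zannier \cite{FZ}, and the irreducibility theorems of \cite{Zan10} and \cite{CDJLZ}.

We treat all rational maps in all dimensions. Call a subset of $\N$ \defi{negligible} if its upper Banach density is zero; ``for \defi{almost all} $n$'' means outside a negligible set.

\begin{theorem}\label{thm:main}
Let $f\colon X\dashrightarrow X$ be a rational map over $K$, let $x\in X(K)$ have a well-defined orbit, and let $\pi\colon Y\to X$ be a finite morphism. Then $\calR$ is the union of a negligible set and finitely many progressions $a+m\N$ with $m\geq 1$.

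The progressions can be chosen so that for each of them there are a normal $K$-variety $X'$, a finite morphism $\rho\colon X'\to X$, rational maps $g\colon X'\dashrightarrow X'$ and $\psi\colon X'\dashrightarrow Y$, a point $x'\in X'(K)$ and an integer $0\le r\le a$ with
\[
\rho\circ g=f^m\circ\rho,\qquad \pi\circ\psi=f^r\circ\rho,\qquad \rho(x')=x_{a-r}.
\]
The $g$-orbit of $x'$ is well defined and Zariski dense, and $\psi$ is defined along it.
\end{theorem}

\begin{remark}
The negligible set cannot be replaced by a finite one. If $f(s,t)=(s+1,t^2)$, $\pi(u,t)=(u^2,t)$ and $x=(0,2)$, then $\calR$ is the set of squares. For endomorphisms of $\PP^N$ of degree at least two, finiteness would contain the dynamical Mordell--Lang conjecture, and we do not prove it.
\end{remark}

The proof also determines the Galois group of $\pi^{-1}(x_n)$ for almost all $n$ (Proposition~\ref{prop:galois}). Part (a) of the next theorem is an analogue of the results of \cite{Zan10}, with isogenies replaced by the covers to which $f$ lifts. Part (b) is the functional equation found in \cite{CJS} for $\PP^1$.

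\begin{theorem}\label{thm:HIT}
Assume in addition that $X$ is irreducible and that the orbit of $x$ is Zariski dense.
\begin{itemize}
\item[(a)] Suppose that the pull-back of $\pi$ by $f^r\circ\rho$ has integral generic fiber for every $r\ge0$ and every irreducible finite cover $\rho$ of $X_{\overline K}$ to which $f$ lifts. Then $\pi^{-1}(x_n)$ is irreducible over $K$ for almost all $n$.
\item[(b)] Let $u\in K(X)^\times$ and $\ell\geq2$. If $u(x_n)$ is an $\ell$-th power in $K$ for a non-negligible set of $n$, then $u\circ f^{r+m}=(u\circ f^r)\,w^\ell$ for some $r\ge0$, $m\ge1$ and $w\in\overline K(X)$.
\end{itemize}
\end{theorem}

Recall that a sequence is \defi{holonomic} if it satisfies a nontrivial linear recurrence with polynomial coefficients. The theorems of \cite{Zan00} and \cite{FZ} concern recurrences with constant coefficients. Dimitrov \cite{Dim} mentions questions of Pisot type alongside his conjectures on Hadamard quotients of $D$-finite series. We prove the holonomic analogue of both theorems.

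\begin{theorem}\label{thm:holonomic}
Let $c_1,\dots,c_e$ be holonomic sequences in $K$, and put
\[
P_n(T)=T^e+c_1(n)T^{e-1}+\dots+c_e(n).
\]
If $P_n$ has a root in $K$ for every $n$, then there is a holonomic sequence $(v_n)$ in $K$ with $P_n(v_n)=0$ for every $n$. In particular, a holonomic sequence of $\ell$-th powers in $K$ is the $\ell$-th power of a holonomic sequence.

If $P_n$ has a root in $K$ only for a non-negligible set of $n$, the same conclusion holds along an infinite arithmetic progression.
\end{theorem}

All three theorems rest on the following form of the Bombieri--Lang conjecture. It is a consequence of \cite[Theorem C(i)]{OAI}, and an independent proof has been announced by Alp\"oge and collaborators \cite{Alp}.

\begin{theorem}[Bombieri--Lang]\label{thm:BL}
Let $W$ be a geometrically integral projective variety of general type and positive dimension over a finitely generated field $K'$ of characteristic zero. Then $W(K')$ is not Zariski dense.
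\end{theorem}

The preprint \cite{OAI} dates from December 2026. We use it exactly once, at the end of \S\ref{subsec:keyproof}.

Cahn, Jones and Spear proposed applying Bombieri--Lang to the pull-back of $Y$ by one iterate of $f$. That variety need not be of general type; for birational $f$ it is birational to $Y$. We use instead the fiber product of the pull-backs by many iterates, in the spirit of Caporaso, Harris and Mazur \cite{CHM} and of Vojta's work on B\"uchi's problem \cite{Voj}. The main work is to find such a product of general type, although the branch loci may overlap and the covers need not be Galois. The geometry needed for this is in Section~\ref{sec:covers}. Theorems~\ref{thm:main} and~\ref{thm:HIT} are proved in Section~\ref{sec:orbits}, and Theorem~\ref{thm:holonomic} in Section~\ref{sec:holonomic}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
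\section{Covers of bounded degree}\label{sec:covers}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Notation}

From now on $k=\overline K$, and $K'$ denotes a finite extension of $K$. In this section $F$ is a function field over $k$ of dimension $d\ge1$. A \defi{model} of $F$ is smooth and projective. Algebraic extensions lie in a fixed algebraic closure $\overline F$, subfields $F_0\subseteq F$ contain $k$, and $\Fo$ is the algebraic closure of $F_0$ in $\overline F$. A prime divisor on a model is \defi{$F_0$-vertical} if its valuation is nontrivial on $F_0$, and \defi{$F_0$-horizontal} otherwise.

\begin{definition}
An \defi{$e$-tower} is an extension $\Omega/F$ generated by all the roots of a set of polynomials of degree at most $e$, whose coefficients lie in one field finitely generated over $\Q$. An algebraic extension $\Omega/F$ is \defi{$F_0$-finite} if $[\Omega\Fo:F\Fo]<\infty$. It is \defi{nondegenerate} if it is not $F_0$-finite for any $F_0$ with $\trdeg_k F_0<d$.
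\end{definition}

The Galois group of an $e$-tower embeds in a product of copies of $S_e$. A free group of rank $c$ has $(e!)^c$ homomorphisms to $S_e$. So if $E/F$ is a finite Galois subextension of an $e$-tower, then
\begin{equation}\label{eq:bounded}
\text{a subgroup of $\Gal(E/F)$ with $c$ generators has order at most $(e!)^{(e!)^c}$.}
\end{equation}

\subsection{Branch divisors}

The first lemma combines two familiar arguments. One is the finiteness of the set of covers with given degree and branch locus, which Hyde and Zieve used for curves. The other is the construction of functions from many divisors, as in \cite{Can}.

\begin{lemma}\label{lem:vertical}
Let $\Omega/F$ be an $e$-tower, $X$ a model of $F$, and $\calB$ the set of prime divisors of $X$ that ramify in $\Omega$.
\begin{itemize}
\item[(a)] $\Omega$ is $F_0$-finite if and only if only finitely many members of $\calB$ are $F_0$-horizontal.
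\item[(b)] Let $F_1,F_2$ be algebraically closed in $F$. If $\Omega$ is $F_1$-finite and $F_2$-finite, then it is $(F_1\cap F_2)$-finite.
\item[(c)] If $\Omega$ is nondegenerate, then some finite sum of members of $\calB$ is big.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that $F_0$ is algebraically closed in $F$. A change of model affects finitely many divisors, so we may also assume that $F_0$ comes from a morphism $X\to Z$. Its geometric generic fiber $V$ has function field $F\Fo$, and the branch locus of $\Omega\Fo$ on $V$ is cut out by the horizontal members of $\calB$. If $\Omega$ is $F_0$-finite, there are finitely many of these. Conversely, if there are finitely many, then $\Gal(\Omega\Fo/F\Fo)$ is a quotient of the fundamental group of an open subset of $V$. It is topologically finitely generated, hence finite by \eqref{eq:bounded}.

For the other parts we use the following observation. Suppose that $\Omega$ is not $F_0$-finite. For a suitable $K'$, the infinitely many $F_0$-horizontal members of $\calB$ are permuted by $\Gal(k/K')$, with finite orbits. The Picard group of $X$ over $K'$ is finitely generated, by the Lang--N\'eron theorem. Hence there is a nonconstant $u\in F$ whose divisor is supported on $F_0$-horizontal members of $\calB$, and we may exclude finitely many of them in advance. Since $u$ has a horizontal zero, $u\notin F_0$.

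(b) Choose $X$ so that $F_1$ and $F_2$ come from morphisms. If the assertion fails, apply the observation to $F_0=F_1\cap F_2$, excluding the divisors that are horizontal for $F_1$ or $F_2$. Then $u$ has no zeros or poles on either generic fiber. So $u\in F_1\cap F_2$, a contradiction.

(c) Let $F_0$ be generated by all functions with divisor supported on $\calB$. By the observation $\Omega$ is $F_0$-finite, so $\trdeg_k F_0=d$. Thus $d$ algebraically independent functions have their poles on $\calB$.
\end{proof}

For a finite Galois extension $E/F$ let $B_X(E)$ be its reduced branch divisor on $X$. Call $X$ \defi{good} for $E$ if $B_X(E)$ has simple normal crossings. Let $0<\eta<1/2$ be rational. We say that $E/F$ is \defi{$\eta$-big} if $K_X+\eta B_X(E)$ is big on some good model.

Let $X$ be good, let $B=B_X(E)$, and let $\mu\colon X_1\to X$ be a surjective generically finite morphism from a smooth projective variety. For a prime divisor $v$ of $X_1$, write $a(v)-1$ for its coefficient in the ramification divisor $K_{X_1}-\mu^*K_X$. Logarithmic forms pull back to logarithmic forms, so the coefficient $v(B)$ of $v$ in $\mu^*B$ satisfies
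\begin{equation}\label{eq:lc}
v(B)\le a(v).
\end{equation}

\begin{lemma}\label{lem:pullback}
Let $E_1$ be a finite Galois extension of $k(X_1)$ containing $E$. Then
\[
K_{X_1}+\eta B_{X_1}(E_1)-\mu^*(K_X+\eta B)
\]
is effective, and its support contains every $v$ with $a(v)\ge2$. In particular, being $\eta$-big is preserved by finite base change and by enlarging $E$.
\end{lemma}

\begin{proof}
If $a(v)\ge2$, the coefficient of $v$ is at least $a(v)-1-\eta a(v)>0$. If $a(v)=1$, then $\mu$ is \'etale at $v$. In that case either $v(B)=0$, or $v(B)=1$ and $v$ ramifies in $E_1$.
\end{proof}

\subsection{Positivity in a tower}

We need two boundedness theorems, valid over algebraically closed fields of characteristic zero.
\begin{itemize}
\item Fix $\varepsilon>0$. The projective varieties $V$ of a given dimension that carry an $\varepsilon$-lc pair $(V,\Delta)$ with $-(K_V+\Delta)$ nef and big form a bounded family \cite[Theorem 1.1]{Bir}.
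\item A finite group of automorphisms of a rationally connected projective variety has a subgroup with a fixed point, whose index is bounded in terms of the dimension. This is \cite[Theorem 4.2]{PS}, made unconditional by the previous result.
\end{itemize}

\begin{proposition}\label{prop:big}
A nondegenerate $e$-tower $\Omega/F$ contains an $\eta$-big finite Galois extension of $F$.
\end{proposition}

\begin{proof}
\emph{Step 1. For every finite normal subgroup $N$ of $\Gal(\Omega/F)$, some finite Galois subextension of $\Omega^N/F$ is not uniruled.}

Suppose not. Exhaust $\Omega^N$ by finite Galois extensions $E_1\subseteq E_2\subseteq\cdots$ of $F$. Let $R_i\subseteq E_i$ be the function field of the base of the maximal rationally connected fibration \cite[IV.5]{Kol}. By functoriality, $R_i$ is stable under $\Gal(E_i/F)$ and $R_i\subseteq R_{i+1}$. The transcendence degree of $R_i$ is less than $d$, and we may assume that it is constant. Then every $R_i$ is algebraic over $F_0=R_1\cap F$.

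The group $\Gal(E_i\Fo/F\Fo)$ acts faithfully on a smooth projective rationally connected variety over $\Fo$ of dimension at most $d$. A subgroup of bounded index fixes a point, and so embeds in $\GL_d$. Its exponent divides $e!$, so its order is bounded by Burnside's theorem. Hence $\Omega^N$ is $F_0$-finite, and so is $\Omega$. This is a contradiction.

\smallskip
\emph{Step 2. Put $\eta_0=\eta/2$. There are a finite Galois subextension $E$ and a good model $X$ such that $K_X+\eta_0B_X(E)$ is pseudoeffective.}

Suppose not. Exhaust $\Omega$ by finite Galois extensions $E_i$, with good models $X_i$ and branch divisors $B_i$. The pair $(X_i,\eta_0B_i)$ is $\frac12$-lc. By \cite[Corollary 1.3.3]{BCHM}, a minimal model program for it ends with a Mori fiber space. Let $F_0$ be the function field of the base, $V$ the geometric generic fiber, and $B_V$ the divisor on $V$ induced by $B_i$. Then $(V,\eta_0B_V)$ is $\frac12$-lc and $-(K_V+\eta_0B_V)$ is ample. So $V$ is uniruled and has a projective embedding of degree bounded independently of $i$.

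A general linear curve section $C$ of $V$ lies in the smooth locus and has bounded genus. By adjunction $-K_V\cdot C$ is bounded above, and hence so is $B_V\cdot C<-K_V\cdot C/\eta_0$. The program extracts no divisors, so the cover of $V$ defined by $E_i\Fo$ is \'etale over $C\smallsetminus B_V$. By Bertini's theorem it remains irreducible over $C$. Therefore $N_i=\Gal(E_i\Fo/F\Fo)$ has a bounded number of generators. By \eqref{eq:bounded}, $|N_i|\le c$ for a constant $c$.

Regard $N_i$ as a subgroup of $\Gal(E_i/F)$. Its fixed field $F\cdot(E_i\cap\Fo)$ is Galois over $F$. This field is uniruled, being fibered with geometric generic fiber $V$. Thus, for each $i$, the normal subgroups of $\Gal(E_i/F)$ of order at most $c$ with uniruled fixed field form a nonempty finite set. These sets form an inverse system under restriction. An element of the inverse limit contradicts Step 1.

\smallskip
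\emph{Step 3.} Take $E$ and $X$ from Step 2. By Lemma~\ref{lem:vertical}(c) there is a finite Galois subextension $E'\supseteq E$ with $B_X(E')$ big. Let $\mu\colon X'\to X$ be birational with $X'$ good for $E'$, and put $B'=B_{X'}(E')$. By Lemma~\ref{lem:pullback},
\[
K_{X'}+\eta B'=\mu^*\bigl(K_X+\eta_0B_X(E)\bigr)+\Delta+\eta_0B',
\]
where $\Delta$ is effective and contains every exceptional divisor. The support of $\Delta+\eta_0B'$ contains that of the big divisor $\mu^*B_X(E')$. So $K_{X'}+\eta B'$ is big.
\end{proof}

\subsection{Fiber products of general type}

If a cover is not Galois, positivity of its branch divisor only makes its canonical class positive on average over the sheets. The next proposition is a law of large numbers: in a product of many independent copies, only the average matters.

\begin{proposition}\label{prop:gentype}
Let $e\ge2$. Let $E/F$ be a compositum of finitely many extensions of degree at most $e$, and assume that its Galois closure is $\frac1{2e}$-big. Then there is an integer $s$ with the following property. If $\tau_1,\dots,\tau_s\colon F\to F$ are $k$-embeddings and the $F$-algebra
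\[
\bigotimes_{i=1}^s\,(F\otimes_{\tau_i,F}E)
\]
is a field, then it is the function field of a variety of general type.
\end{proposition}

\begin{proof}
Let $X$ be a good model for the Galois closure, with branch divisor $B$ and $K_X+B/(2e)$ big. Let $\pi\colon Y\to X$ be the normalization in $E$. By Abhyankar's lemma $Y$ has quotient singularities. So it is $\Q$-factorial and Cohen--Macaulay, and $\pi$ is flat. For a divisor $D$ on $Y$ write $\overline D=\pi_*D/\deg\pi$.

Let $R$ be the ramification divisor of $\pi$, and put $D=\pi^*K_X+R/2$. Each component of $B$ ramifies in a subcover of degree at most $e$, and $R$ dominates the pull-back of the ramification divisor of that subcover. Hence $\overline R\ge B/e$, and $\overline D$ is big. Moreover, for every surjective generically finite $p\colon W\to Y$ with $W$ smooth and projective,
\begin{equation}\label{eq:KW}
K_W\ge p^*D.
\end{equation}
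To see this, apply \eqref{eq:lc} to $\mu=\pi\circ p$. Since $R\le\pi^*B$, a prime divisor $v$ with $a(v)\ge2$ has $a(v)-1\ge a(v)/2\geq v(R)/2$. If $a(v)=1$, then $\mu$ is \'etale at $v$ and $v(R)=0$.

Choose a divisor $Q$ on $X$ such that $A=D+\pi^*Q$ and $\overline A=\overline D+Q$ are ample. Choose $c\ge1$ with $c\,\pi^*\overline A-A$ nef, and $0<\delta<1$ with $\overline D-\delta\overline A$ big. The integer $s$ will depend only on $c$, $\delta$ and $d$.

Let $X_*$ be a model on which each $\tau_i$ gives a morphism $g_i\colon X_*\to X$. Let $W_0$ be the fiber product over $X_*$ of the $s$ pull-backs of $Y$. It is finite and flat over $X_*$ with integral generic fiber, so it is integral. Write $A_i,D_i$ for the pull-backs of $A,D$ by the $i$-th projection $W_0\to Y$. Write $\overline A_i,\overline D_i,Q_i$ for the pull-backs of $\overline A,\overline D,Q$ by its composition with $\pi$. The classes $A_i$ and $\overline A_i$ are nef and big.

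The map from $W_0$ that forgets the $i$-th factor is a base change of $\pi$. So the projection formula gives the following rule: in an intersection product of classes $A_j$ and $\overline A_j$ in which $A_i$ occurs exactly once, $A_i$ may be replaced by $\overline A_i$.

For positive real numbers $w_i$ put
\[
P=\sum_i w_iA_i,\qquad \overline P=\sum_i w_i\overline A_i .
\]
Subject to $\prod w_i=1$, the function $\overline P^{\,d}$ attains a minimum, because $\overline P^{\,d}\ge w_i^d\,\overline A_i^{\,d}$ for each $i$. Choose the $w_i$ at this minimum. By Lagrange's condition,
\[
w_i\overline A_i\cdot\overline P^{\,d-1}=\overline P^{\,d}/s\qquad(1\le i\le s).
\]
If $d\ge2$, the Hodge index inequality then gives $(w_i\overline A_i)^2\cdot\overline P^{\,d-2}\le\overline P^{\,d}/s^2$.

Expand $P^j\cdot\overline P^{\,d-j}$ and $\overline P^{\,d}$ as sums over $(i_1,\dots,i_d)$. By the rule above, the terms with distinct indices agree. The other terms of $\overline P^{\,d}$ add up to at most $\binom d2\overline P^{\,d}/s$. Every term of $P^j\cdot\overline P^{\,d-j}$ lies between $0$ and $c^d$ times the corresponding term of $\overline P^{\,d}$. Therefore
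\begin{equation}\label{eq:LLN}
\bigl|P^j\cdot\overline P^{\,d-j}-\overline P^{\,d}\bigr|\le\frac{c^d}{s}\binom d2\,\overline P^{\,d}\qquad(0\le j\le d).
\end{equation}

Pass to a resolution $W$ of $W_0$, and let $t$ be the largest number with $P-t\overline P$ pseudoeffective. For $d=1$ we have $t=1$. For $d\ge2$, the Diskant inequality for nef and big classes \cite[Theorem F]{BFJ} reads
\[
\Bigl((P^{d-1}\cdot\overline P)^{\frac1{d-1}}-t\,(\overline P^{\,d})^{\frac1{d-1}}\Bigr)^d\le(P^{d-1}\cdot\overline P)^{\frac d{d-1}}-P^d\,(\overline P^{\,d})^{\frac1{d-1}}.
\]
With \eqref{eq:LLN}, it shows that $t\ge1-\delta$ once $s$ is large in terms of $c,\delta,d$. Writing $\succeq$ for a pseudoeffective difference, we conclude from \eqref{eq:KW} that
\[
\Bigl(\sum_i w_i\Bigr)K_W\succeq\sum_i w_iD_i=P-\sum_i w_iQ_i\succeq\sum_i w_i\bigl(\overline D_i-\delta\overline A_i\bigr).
\]
The right side is big, so $W$ is of general type.
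\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An irreducibility theorem for orbits}\label{sec:orbits}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Notation}\label{subsec:notation}

Our induction passes to rational quotients, where an orbit may meet the indeterminacy locus. We therefore allow slightly more general sequences. Let $X$ be a geometrically irreducible variety, $f$ a dominant rational self-map, and $(x_n)$ a sequence of points, all defined over some $K'$. Assume the following.
\begin{itemize}
\item[(S1)] For every proper closed subset $Z\subset X$, we have $x_n\notin Z$ for almost all $n$.
\item[(S2)] We have $x_{n+1}=f(x_n)$ for almost all $n$.
\end{itemize}
Put $F=k(X)$, extend $f^*\colon F\to F$ to an automorphism $\sigma$ of $\overline F$, and set
\[
M=\bigcup_{j\ge0}\sigma^{-j}F .
\]

A \defi{presentation} of a finite extension $L/M$ is a pair $(j,E)$, where $E/F$ is finite, $EM=\sigma^jL$ and $[E:F]=[L:M]$. Presentations exist. If $(j,E)$ is one, then so is its \defi{shift} $(j+i,F\sigma^iE)$ for $i\ge0$; the shift is the pull-back of the cover by $f^i$. Any two presentations have a common shift.

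A finite extension $E/F$ comes from a generically finite map $Y\to X$ over some $K'$. Call it \defi{visited} if, for some such choice, $x_n$ lifts to $Y(K')$ for a non-negligible set of $n$. Call it \defi{split} if, for some such choice, all points above $x_n$ are $K'$-rational for almost all $n$. By (S1) the choice of birational model does not matter, and by (S2) both properties are unchanged by shifting. So they make sense for finite extensions of $M$. They are preserved by $\sigma$, by $M$-isomorphisms, and by passing to subextensions.

A finite extension of $M$ is \defi{periodic} if it lies in a finite Galois extension $C/M$ with $\sigma C=C$. It is enough that $\sigma^mC=C$ for some $m\geq1$, since we may take a compositum. Suppose that $\sigma C=C$ and that $(j,E)$ is a presentation of $C$. Then $(j+1,E)$ and $(j+1,F\sigma E)$ are presentations as well. Passing to a common shift, we obtain a Galois extension $A/F$ with
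\begin{equation}\label{eq:A}
AM=C,\qquad [A:F]=[C:M],\qquad A=F\sigma A .
\end{equation}
In particular, $f$ lifts to the cover defined by $A$.

\begin{definition}
The triple $(X,f,(x_n))$ is a \defi{system} if it satisfies (S1), (S2) and
\begin{itemize}
\item[(S3)] every periodic extension of $M$ is split.
\end{itemize}
\end{definition}

\subsection{Visited extensions}

The results of the introduction will be deduced from the following statement.

\begin{theorem}\label{thm:key}
In a system, every visited extension of $M$ is periodic.
\end{theorem}

We first record three lemmas. We will use the following consequence of integrality.
\begin{itemize}
\item[($*$)] If $\psi$ is a rational map from a normal variety and $\pi$ is a finite morphism, then $\psi$ is defined wherever $\pi\circ\psi$ is.
\end{itemize}

\begin{lemma}\label{lem:orbit}
A well-defined Zariski dense orbit on a geometrically irreducible variety is a system.
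\end{lemma}

\begin{proof}
By \cite{BGT}, the set of $n$ with $x_n\in Z$ is a union of a negligible set and finitely many infinite progressions. A progression would confine the orbit to finitely many subvarieties of dimension at most $\dim Z$. This proves (S1), and (S2) is clear.

For (S3), let $X'$ be the normalization of $X$ in a field $A$ as in \eqref{eq:A}, let $g$ be the lift of $f$, and let $x'$ lie above $x_0$. Choose $K'$ over which $X'$, $g$, $x'$ and the Galois action are defined. By ($*$) the $g$-orbit of $x'$ is well defined. Its translates under the Galois group are $K'$-rational, and they fill the fibers above the $x_n$.
\end{proof}

The next lemma rests on Bergelson's intersectivity argument \cite{Ber}.

\begin{lemma}\label{lem:recurrence}
Let $L/M$ be visited. There is a non-negligible set $J\subseteq\N$ such that, for every finite $S\subseteq J$, some field factor $L_S$ of the $M$-algebra $\bigotimes_{j\in S}\sigma^jL$ is visited.
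\end{lemma}

\begin{proof}
Let $I$ be a non-negligible set of times at which $x_n$ lifts to a $K'$-point of a presentation of $L$. Furstenberg's correspondence principle gives a probability space with measure $\nu$, a measure-preserving map $T$, and a set $U$ of positive measure such that the upper Banach density of $\bigcap_{j\in S}(I-j)$ is at least $\nu(\bigcap_{j\in S}T^{-j}U)$ for all finite $S$. Discard those finite intersections that have measure zero; there are countably many. By Fatou's lemma, some remaining point $\omega$ has a set of visits $J=\{j:T^j\omega\in U\}$ of positive upper density.

For finite $S\subseteq J$ the set $\bigcap_{j\in S}(I-j)$ is then not negligible. At almost all of these times, $x_n$ lifts to the fiber product of the shifts by $j\in S$. After a further shift, the components of this product are presentations of the factors of $\bigotimes_{j\in S}\sigma^jL$. One of them is visited.
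\end{proof}

The last lemma is a form of the finiteness of the core of a difference field extension; compare \cite{Bab}.

\begin{lemma}\label{lem:core}
Let $\widetilde L/M$ be finite and Galois, and let $\Lambda$ be the compositum of the fields $\sigma^j\widetilde L$, $j\in\Z$. The periodic subextensions of $\Lambda$ generate a finite Galois extension $C/M$ with $\sigma C=C$.
\end{lemma}

\begin{proof}
Let $\Lambda_{[a,b]}$ be the compositum for $a\le j\le b$. The degrees $[\Lambda_{[-i,1]}:\Lambda_{[-i,0]}]$ do not increase with $i$, so they equal a constant $\lambda$ for $i\ge i_0$. Hence $\Lambda_{[-t,i_0]}$ and $\Lambda_{[0,i_0+t]}$ have degree $\lambda^t$ over $\Lambda_{[0,i_0]}$, and their compositum has degree $\lambda^{2t}$. So their intersection is $\Lambda_{[0,i_0]}$. A $\sigma$-stable finite subextension of $\Lambda$ lies in some $\Lambda_{[a,b]}$, hence in all its translates, hence in $\Lambda_{[0,i_0]}$. Every periodic subextension lies in a $\sigma$-stable finite Galois one.
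\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}\label{subsec:keyproof}

We argue by induction on $d=\dim X$, the case $d=0$ being trivial. Suppose that $L$ is visited and not periodic.

\smallskip
\emph{Step 1. Removing the periodic part.} Apply Lemma~\ref{lem:core} to the Galois closure of $L$, and take $A$ as in \eqref{eq:A}. Let $X'\to X$ be the corresponding cover and $g$ the lift of $f$. By (S3), for a suitable $K'$ almost every $x_n$ has a lift $x'_n\in X'(K')$. We choose the lifts successively, taking $x'_{n+1}=g(x'_n)$ whenever this is a point above $x_{n+1}$. At the remaining negligible set of times we choose any point of $X'(K')$.

Then $(X',g,(x'_n))$ satisfies (S1) and (S2), and its field $\bigcup_j\sigma^{-j}A$ is $C$. A periodic extension of $C$ is periodic over $M$, so (S3) holds too. Some field factor of $L\otimes_MC$ is visited in the new system. It lies in $\Lambda$, and it is not periodic because it contains a conjugate of $L$. After replacing the system and $L$, we may therefore assume:
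\begin{itemize}
\item[($\dagger$)] $L$ lies in a Galois extension $\Lambda/M$ with $\sigma\Lambda=\Lambda$ whose only periodic subextension is $M$.
\end{itemize}

Replacing $L$ by some $\sigma^jL$, we may assume that it has a presentation $(0,E)$. Let $e=[E:F]\ge2$, and let $\widetilde E$ be the Galois closure of $E/F$. Take $J$ and the fields $L_S\subseteq\Lambda$ from Lemma~\ref{lem:recurrence}. For $I\subseteq\N$ let $\Omega_I$ be the compositum of the fields $F\sigma^j\widetilde E$, $j\in I$. It is an $e$-tower, and $L_S\subseteq\Omega_SM$.

\smallskip
\emph{Step 2. The tower $\Omega_J$ is nondegenerate.} Suppose not. Consider the pairs $(I,F_0)$ with $I\subseteq J$ not negligible, $F_0$ algebraically closed in $F$, and $\Omega_I$ $F_0$-finite. Choose one with $\trdeg_kF_0$ minimal; this number is less than $d$.

There is $m\ge1$ such that $I'=I\cap(I+m)$ is not negligible. Put $F_1=F\cap\sigma^m\Fo$. The tower $\Omega_{I+m}=F\sigma^m\Omega_I$ is $F_1$-finite. By Lemma~\ref{lem:vertical}(b), $\Omega_{I'}$ is $(F_0\cap F_1)$-finite. Now $F_0$ and $F_1$ are algebraically closed in $F$ and have the same transcendence degree, so minimality forces $F_0=F_1$. Thus $\sigma^mF_0\subseteq F_0$ and $\sigma^m\Fo=\Fo$.

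Let $\phi\colon X\dashrightarrow Z$ correspond to $F_0$, and let $h$ be the self-map of $Z$ induced by $f^m$. For $0\le b<m$, the triple $(Z,h,(\phi(x_{b+mn})))$ satisfies (S1) and (S2), where undefined terms are chosen arbitrarily. Its field is
\[
M_0=\bigcup_j\sigma^{-mj}F_0=M\cap\Fo .
\]
For a finite extension $L_0/M_0$, the pull-back by $\phi$ of a presentation of $L_0$ is a presentation of $L_0M$. Its fiber over $x_n$ is the original fiber over $\phi(x_n)$, for almost all $n$. If $L_0$ is periodic, then so is $L_0M$. Hence the $m$ triples satisfy (S3). Moreover, if $L_0M$ is visited, then $L_0$ is visited in one of these $m$ systems.

Let $S\subseteq I$ be finite and put $L_0=L_S\cap\Fo$. The field $L_0M\subseteq L_S$ is visited, so $L_0$ is periodic by induction. By ($\dagger$) we get $L_0=M_0$. Therefore $L_S$ and $\Fo$ are linearly disjoint over $M_0$, and
\[
[L_S:M]=[L_S\Fo:M\Fo]\le[\Omega_I\Fo:F\Fo].
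\]
So the number of subextensions of $L_S/M$ is bounded independently of $S$. But $L_S$ contains a copy of $\sigma^jL$ for every $j\in S$. These extensions are pairwise non-isomorphic, since otherwise a power of $\sigma$ would fix the Galois closure of $L$. For large $S$ this is a contradiction.

\smallskip
\emph{Step 3. A visited cover of general type.} By Proposition~\ref{prop:big} and Lemma~\ref{lem:pullback}, $\Omega_S$ is $\frac1{2e}$-big for some finite $S\subseteq J$. For large $i$, the field $L_S$ has a presentation $(i,E')$ in which $E'$ is a factor of $\bigotimes_{j\in S}F\sigma^{i+j}E$. Thus $E'$ is a compositum of extensions of degree $e$. Its Galois closure $F\sigma^i\Omega_S$ is a finite base change of $\Omega_S$, so it is $\frac1{2e}$-big. Let $s$ be the integer attached to $E'$ by Proposition~\ref{prop:gentype}.

The extension $L'=E'M$ is visited, and its Galois closure $\widetilde L'$ lies in $\Lambda$. Let $J'$ be the set attached to $L'$ by Lemma~\ref{lem:recurrence}. If $N/M$ is any finite Galois extension, then $N\cap\sigma^j\widetilde L'=M$ for all but finitely many $j$. Otherwise one Galois extension $N_0\ne M$ would satisfy $\sigma^{-j}N_0\subseteq\widetilde L'$ for infinitely many $j$. Then $N_0$ would be periodic, contrary to ($\dagger$).

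We can therefore choose $j_1,\dots,j_s\in J'$ successively so that the fields $\sigma^{j_a}\widetilde L'$ are linearly disjoint over $M$. Then $\bigotimes_a\sigma^{j_a}L'$ is a field, and it is visited by the choice of $J'$. It is presented by $\bigotimes_aF\sigma^{j_a}E'$, which by Proposition~\ref{prop:gentype} is the function field of a variety $W$ of general type. For some $K'$, a non-negligible set of the $x_n$ lift to $W(K')$. By (S1), $W(K')$ is Zariski dense. This contradicts Theorem~\ref{thm:BL}. \qed

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:HIT}}

We now descend from $k$ to $K$. Assume first that $X$ is irreducible, that the orbit of $x$ is dense, and that $Y$ is integral and dominates $X$. A variety with a dense set of $K$-points is geometrically irreducible once it is irreducible, so Lemma~\ref{lem:orbit} applies.

Put $F_K=K(X)$ and $M_K=\bigcup_j\sigma^{-j}F_K$. Presentations over $F_K$ are defined as in \S\ref{subsec:notation}. Call a finite extension of $M_K$ periodic if its compositum with $k$ is periodic over $M$. Such an extension lies in a finite Galois extension $C/M_K$ with $\sigma C=C$. Indeed, take a $\sigma$-stable finite Galois extension of $M$ containing it. Adjoin to $M_K$ all $M_K$-conjugates of a generator, together with a sufficiently large finite Galois extension of $K$.

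Start from the Galois closure of $K(Y)M_K$ over $M_K$, and adjoin such a field $C$ containing its maximal periodic subextension. The maximal periodic subextension of the result is exactly $C$. Taking a presentation, we obtain $r\ge0$ and finite Galois extensions $F_K\subseteq A\subseteq E$ such that:
\begin{itemize}
\item $E$ contains $\sigma^rK(Y)$ and is linearly disjoint from $M_K$ over $F_K$;
\item $A=F_K\sigma A$, and $AM_K=C$ is the maximal periodic subextension of $EM_K$.
\end{itemize}
Put $G=\Gal(E/F_K)$ and $G_0=\Gal(E/A)$. Conjugation by $\sigma$ is an automorphism of the finite group $G/G_0=\Gal(C/M_K)$; let $m$ be its order. Let $X_E\to X_A\to X$ be the normalizations, and let $U\subseteq X$ be a dense open set over which $X_E$ is a $G$-torsor. For $x_n\in U$, let $D_n\subseteq G$ be the decomposition group at $x_n$, defined up to conjugacy.

\begin{proposition}\label{prop:galois}
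For almost all $n$ we have $D_n\supseteq G_0$. For $x_n\in U$, the conjugacy class of $D_nG_0$ depends only on $n$ modulo $m$.
\end{proposition}

\begin{proof}
Suppose that $D_n$ is conjugate to a given subgroup $H$ for a non-negligible set of $n$. At these times $x_n$ lifts to a $K$-point of $X_E/H$. So this cover and all its shifts have dense sets of $K$-points, and they are geometrically irreducible. Hence $E^Hk$ is a presentation of $E^HM$, and it is visited. By Theorem~\ref{thm:key}, $E^HM_K$ is periodic. Thus $H\supseteq G_0$. Since $G$ has finitely many subgroups, the first assertion follows.

The lift $g$ of $f^m$ to $X_A$ given by $\sigma^m$ is defined over $K$ and commutes with $G/G_0$. Let $y\in X_A(k)$ lie above $x_n\in U$. By ($*$) its $g$-orbit is well defined. If an element of $\Gal(k/K)$ sends $y$ to $\gamma y$ with $\gamma\in G/G_0$, then it sends $g^i(y)$ to $\gamma g^i(y)$ for all $i\geq0$. This proves the second assertion.
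\end{proof}

Let $\Sigma$ be the $G$-set of embeddings of $\sigma^rK(Y)$ into $E$ over $\sigma^rF_K$. For almost all $n$, the geometric fiber of $\pi$ over $x_{n+r}$ is identified with $\Sigma$, and $\Gal(k/K)$ acts on it through $D_n$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The closures of the tails of the orbit stabilize, and $f$ permutes the components of the stable closure. So we may discard finitely many terms, pass to residue classes, and replace $X$ by an irreducible orbit closure. Components of the restriction of $Y$ that do not dominate $X$ contribute a negligible set, by (S1). Treating the other reduced components one at a time, we are in the situation above.

Fix a residue class modulo $m$, and let $H$ represent the common conjugacy class of the groups $D_nG_0$ on it. By Proposition~\ref{prop:galois}, $D_n$ is conjugate to $H$ for almost all $n$ in the class. If $H$ has no fixed point on $\Sigma$, then $n+r\notin\calR$ for almost all such $n$.

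Suppose that $H$ has a fixed point. Let $X'=X_E/H$, with its map $\rho$ to $X$. The fixed embedding defines $\psi\colon X'\dashrightarrow Y$ with $\pi\circ\psi=f^r\circ\rho$. Since $H\supseteq G_0$, the variety $X'$ is a quotient of $X_A$, and $g$ descends to it. Choose $n$ in the class with $x_n\in U$. Then there is $x'\in X'(K)$ above $x_n$. By ($*$), the maps $g$ and $\psi$ are defined along the orbit of $x'$, and this orbit is dense by (S1). For every $i\ge0$, the point $\psi(g^i(x'))\in Y(K)$ lies above $x_{n+r+mi}$. So $\calR$ contains the whole progression $n+r+m\N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HIT}]
(a) By (S1) we may assume that $Y$ is integral. The map $f$ lifts to the cover of $X_k$ with function field $Ak$. By hypothesis, the pull-back of $\pi$ by $f^r$ remains generically irreducible over $Ak$, and hence over $A$. So $G_0$ is transitive on $\Sigma$, and Proposition~\ref{prop:galois} applies.

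(b) Every field factor of $M[T]/(T^\ell-u)$ is isomorphic to $M(u^{1/\ell})$, and one of them is visited. By Theorem~\ref{thm:key}, $u$ is an $\ell$-th power in a finite Galois extension $C/M$ with $\sigma C=C$. The group $(M^\times\cap C^{\times\ell})/M^{\times\ell}$ is finite, and $\sigma$ acts on it. So $\sigma^mu/u\in M^{\times\ell}$ for some $m\geq1$. Now apply $\sigma^r$ with $r$ large.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Roots of holonomic sequences}\label{sec:holonomic}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Covers of linear difference equations}

Let $\Phi\in\GL_N(k(t))$, and let $U(n)\in\GL_N(k)$ satisfy $U(n+1)=\Phi(n)U(n)$ for large $n$. Identify two sequences if they eventually agree, and let $\sigma$ be the shift. Let $R$ be the ring of sequences generated by $k(t)$, the entries of $U$, and $1/\det U$. We use the following facts from difference Galois theory \cite[Proposition 4.1 and Theorem 1.13]{vdPS}. The ring $R$ is a Picard--Vessiot ring. In particular, it has no nonzero proper $\sigma$-stable ideal. Also, $\Spec R$ is a torsor over $k(t)$ under a linear algebraic group $G$ defined over $k$, whose action commutes with $\sigma$.

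\begin{lemma}\label{lem:PV}
Suppose that $R$ is a domain. Let $E$ be a finite extension of its fraction field to which $\sigma$ extends. If $v\in E$ is integral over $R$, then the elements $\sigma^iv$ span a finite-dimensional $k(t)$-vector space.
\end{lemma}

\begin{proof}
Comparing degrees shows that $\sigma$ is an automorphism of $E$. The algebraic closure of $k(t)$ in $E$ is a cover of $\PP^1$ whose branch locus is invariant under $t\mapsto t+1$. It is branched at most at $\infty$, so it is trivial. Let $R'$ be the integral closure of $R$ in $E$. Then $\Spec R$ and $\Spec R'$ are geometrically irreducible over $k(t)$, and so $G$ is connected. The branch locus of $\Spec R'\to\Spec R$ is a proper closed $\sigma$-stable subset, so it is empty.

Over $\overline{k(t)}$, then, $\Spec R'$ is a connected finite \'etale cover of $G$. In characteristic zero such a cover is the base change of an isogeny $G'\to G$ of connected groups over $k$. Hence, over $\overline{k(t)}$, the action of $G$ lifts to a simply transitive action of $G'$ on $\Spec R'$. The lifted action is unique, because $G'$ is connected and the cover is \'etale. By uniqueness it is defined over $k(t)$ and commutes with $\sigma$.

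The element $v$ lies in a finite-dimensional representation $V\subseteq R'$ of $G'$ over $k$. Since $\Spec R'$ is a torsor, $\Hom_{G'}(V,R')$ has dimension $\dim_kV$ over $k(t)$. This space is $\sigma$-stable. So the images of its elements span a finite-dimensional $\sigma$-stable subspace of $R'$ containing $v$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:holonomic}}

Using companion matrices, choose $\Phi\in\GL_N(K(t))$ and a solution $U(n)\in\GL_N(K)$, $n\ge n_0$, such that each $c_i$ is a $K$-linear combination of entries of $U$ for $n\geq n_0$. For $n_0$ large, the points $x_n=(n,U(n))$ form a well-defined orbit of
\[
f(t,U)=(t+1,\Phi(t)U)
\]
on $X=\A^1\times\GL_N$. Regard the $c_i$ as regular functions on $X$. The equation $T^e+c_1T^{e-1}+\dots+c_e=0$ defines a finite morphism $\pi\colon Y\to X$.

Apply Theorem~\ref{thm:main}, and consider one of the progressions $a+m\N$, with its data $X',\rho,g,\psi,x',r$. The variety $\rho(X')$ is the closure of the points $x_{a-r+mn}$. Take $n$ as the new coordinate on $\A^1$. Then the coordinate ring of the generic fiber of $\rho(X')_k\to\A^1$ is the ring $R$ attached to the matrices $U(a-r+mn)$. It is a domain, and $g^*$ extends its shift to $E=k(X')$.

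Since $\pi\circ\psi=f^r\circ\rho$, the function $v=T\circ\psi$ is integral over $R$. By Lemma~\ref{lem:PV}, the sequence $v(g^n(x'))$ satisfies a nontrivial linear recurrence over $k[t]$. Its terms lie in $K$, so it also satisfies one over $K[t]$. Its $n$-th term is a root of $P_{a+mn}$. This proves the last assertion of the theorem.

If $P_n$ has a root for every $n$, the complement of the progressions is negligible and eventually periodic, hence finite. Holonomic sequences are stable under passing to subprogressions, interlacing, and changing finitely many terms. So the roots found on the progressions can be assembled into one holonomic sequence. \qed

\subsection{Closing remarks}

The hypothesis of Theorem~\ref{thm:HIT}(a) is sometimes automatic. Let $f$ be an automorphism of $\A^d$ with no invariant hypersurface over $k$. A cover to which $f$ lifts has invariant branch locus, so it is \'etale and hence trivial. Thus, along any Zariski dense orbit of $f$, almost all fibers of every geometrically integral finite cover are irreducible.

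Finally, $\pi$ cannot be an arbitrary morphism in Theorem~\ref{thm:main}. Take $K=\Q$, $f(t)=t+1$, $x=0$ and $\pi(u,v,w)=u^2+v^2+w^2$. Then $\calR$ consists of the $n\geq0$ not of the form $4^i(8j+7)$. For every $m\geq1$, both $\calR$ and its complement contain an infinite progression of multiples of $m$. So $\calR$ is not a union of a negligible set and finitely many progressions.

\begin{thebibliography}{CDJLZ22}

\bibitem[AAC26]{Alp} L.~Alp\"oge, Anonymous and Claude, announcement and Lean archive on Vojta's conjecture, 7 December 2026.

\bibitem[Bab62]{Bab} A.~E. Babbitt, Jr., \emph{Finitely generated pathological extensions of difference fields}, Trans. Amer. Math. Soc. \textbf{102} (1962), 63--81.

\bibitem[BGT15]{BGT} J.~P. Bell, D.~Ghioca and T.~J. Tucker, \emph{The dynamical Mordell--Lang problem for Noetherian spaces}, Funct. Approx. Comment. Math. \textbf{53} (2015), 313--328.

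\bibitem[Ber85]{Ber} V.~Bergelson, \emph{Sets of recurrence of $\Z^m$-actions and properties of sets of differences in $\Z^m$}, J. London Math. Soc. (2) \textbf{31} (1985), 295--304.

\bibitem[Bir21]{Bir} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. (2) \textbf{193} (2021), 347--405.

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~D. Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BFJ09]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009), 279--308.

\bibitem[CJS19]{CJS} J.~Cahn, R.~Jones and J.~Spear, \emph{Powers in orbits of rational functions: cases of an arithmetic dynamical Mordell--Lang conjecture}, Canad. J. Math. \textbf{71} (2019), 773--817; arXiv:1512.03085.

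\bibitem[Can10]{Can} S.~Cantat, \emph{Invariant hypersurfaces in holomorphic dynamics}, Math. Res. Lett. \textbf{17} (2010), 833--841.

\bibitem[CHM97]{CHM} L.~Caporaso, J.~Harris and B.~Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. \textbf{10} (1997), 1--35.

\bibitem[CDJLZ22]{CDJLZ} P.~Corvaja, J.~L. Demeio, A.~Javanpeykar, D.~Lombardo and U.~Zannier, \emph{On the distribution of rational points on ramified covers of abelian varieties}, Compos. Math. \textbf{158} (2022), 2109--2155.

\bibitem[Dim13]{Dim} V.~Dimitrov, \emph{A note on a generalization of the Hadamard quotient theorem}, arXiv:1309.1920.

\bibitem[FZ07]{FZ} A.~Ferretti and U.~Zannier, \emph{Equations in the Hadamard ring of rational functions}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{6} (2007), 457--475.

\bibitem[Kol96]{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

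\bibitem[OAI26]{OAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, 11 December 2026.

\bibitem[Pak20]{Pak} F.~Pakovich, \emph{Algebraic curves $A^{\circ l}(x)-U(y)=0$ and arithmetic of orbits of rational functions}, Mosc. Math. J. \textbf{20} (2020), 153--183.

\bibitem[PS16]{PS} Yu.~Prokhorov and C.~Shramov, \emph{Jordan property for Cremona groups}, Amer. J. Math. \textbf{138} (2016), 403--418.

\bibitem[vdPS97]{vdPS} M.~van der Put and M.~F. Singer, \emph{Galois theory of difference equations}, Lecture Notes in Math. \textbf{1666}, Springer, 1997.

\bibitem[Voj00]{Voj} P.~Vojta, \emph{Diagonal quadratic forms and Hilbert's tenth problem}, Contemp. Math. \textbf{270} (2000), 261--274.

\bibitem[Zan00]{Zan00} U.~Zannier, \emph{A proof of Pisot's $d$th root conjecture}, Ann. of Math. (2) \textbf{151} (2000), 375--383.

\bibitem[Zan10]{Zan10} U.~Zannier, \emph{Hilbert irreducibility above algebraic groups}, Duke Math. J. \textbf{153} (2010), 397--425.

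\end{thebibliography}

\end{document}
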